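\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\bba}{\mathbb{A}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Abelian Varieties and Eventually Hilbertian Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $A$ be a non-trivial abelian variety over a field $K$, of any characteristic, which is not locally finite. Either the rank of $A(K)$ equals the cardinality of $K$, or the perfect closure of $K$ satisfies Hilbert's irreducibility theorem in every sufficiently large degree. In particular, the rank is infinite if the absolute Galois group of $K$ has a non-trivial prosolvable normal subgroup, or if infinitely many positive integers are not degrees of separable extensions of $K$.
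\end{abstract}
\maketitle

\section{Introduction}
For a field $K$, write $G_K=\Gal(K^{\sep}/K)$.

\begin{definition}
A perfect field $K$ is \emph{eventually Hilbertian} if it has the following property. For every smooth connected $K$-variety $V$ with a $K$-point, every connected finite \'etale cover $T\to V$, and every $n$ which is sufficiently large in terms of the cover, there are an extension $L/K$ of degree $n$ and a point $v\in V(L)$ such that the $L$-scheme $T_v$ is connected. An arbitrary field is eventually Hilbertian if its perfect closure is.
\end{definition}

A field is called cyclic if $G_K$ is procyclic. Cyclic fields are not eventually Hilbertian, since a $(\bbz/2\bbz)^2$-cover has no connected fiber over any of their finite extensions. Nor is the Hahn series field $\bbq((t^{\bbq}))$, although it has the same absolute Galois group as $\bbq$: for $x\neq0$ in any finite extension, either $1+tx$ or $1+t/x$ is a square.

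Im and Larsen \cite{IL1} proved that a non-trivial abelian variety has a Zariski-dense group of rational points, of infinite rank, over every cyclic field of characteristic $\neq2$ which is not locally finite (that is, not algebraic over a finite field). We show that any failure of the above property has this effect. Write $\rk A(K)=\dim A(K)\otimes\bbq$. This rank never exceeds the cardinality $|K|$.

\begin{thm}
\label{Main}
Suppose that $K$ is neither locally finite nor eventually Hilbertian. Then for every non-trivial abelian variety $A/K$, the group $A(K)$ is Zariski-dense in $A$ and
$$\rk A(K)=|K|.$$
\end{thm}

Thus, over a field which is not locally finite, a single non-trivial abelian variety of finite rank forces an irreducibility theorem for all covers. The degrees can be bounded explicitly, and for split embedding problems the bound takes the following form.

\begin{thm}
\label{Embedding}
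Suppose that $K$ is not locally finite and that $\rk A(K)<|K|$ for some non-trivial abelian variety $A/K$. There is a constant $c$, depending only on $A$, with the following property. Let $K'/K$ be a finite Galois extension, $E$ a group of order $N$, and $\alpha\colon E\to\Gal(K'/K)$ a split surjection. For every $n\ge(2N)^{cN}$ there are a separable extension $L/K$ of degree $n$ and a continuous surjective homomorphism $\rho\colon G_L\to E$ such that $\alpha(\rho(\sigma))=\sigma|_{K'}$ for all $\sigma\in G_L$.
\end{thm}

This yields criteria which depend only on $G_K$. A finite group is \emph{involved} in a profinite group if it is a continuous quotient of a closed subgroup.

\begin{thm}
\label{Rank}
Suppose that $K$ is not locally finite and satisfies one of the following conditions:
\begin{enumerate}
\item $G_K$ has a non-trivial closed normal subgroup in which some finite group is not involved.
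\item $G_K$ has two non-trivial closed normal subgroups with trivial intersection.
\item For infinitely many $n$, there is no separable extension of $K$ of degree $n$.
\item For some prime $p$ and some $\kappa<1$, there are infinitely many $n$ such that
$$|\Hom_{\mathrm{cont}}(G_L,\bbz/p\bbz)|\le(\log n)^{\kappa}$$
for every separable extension $L/K$ of degree $n$.
\end{enumerate}
Then for every non-trivial abelian variety $A/K$, the group $A(K)$ is Zariski-dense in $A$ and has rank $|K|$.
\end{thm}

Condition (1) holds if $G_K$ has a non-trivial closed normal prosolvable subgroup, for instance a non-trivial center or Frattini subgroup. Nothing is required of the quotient by this subgroup.

Let $K_0$ be an infinite finitely generated field. Frey and Jarden \cite{FyJ} proved that non-trivial abelian varieties have infinite rank over the fixed field of almost every $e$-tuple in $G_{K_0}$, and Larsen's conjecture \cite{La} predicts this for every $e$-tuple. Theorem~\ref{Rank} proves the conjecture for a class of groups which has every finitely generated profinite group $G$ among its quotients. Indeed, the universal Frattini cover of $G\times\bbz/2\bbz$ is finitely generated and projective, so it occurs as a closed subgroup of $G_{K_0}$ \cite[\S18.5, Chap.~22]{FJ}. Its Frattini subgroup is non-trivial, so the theorem applies to every such occurrence. We do not prove the full conjecture. In particular, we do not settle the case that $G_K$ is itself free of finite rank $\ge2$; see Remark~\ref{free}.

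The multiplicity statement of \cite{IL1} for eigenvalues of an automorphism extends as follows.

\begin{thm}
\label{Spectrum}
Let $K$ be as in Theorem~\ref{Main} or Theorem~\ref{Rank}, and let $A/K$ be a non-trivial abelian variety. For each finite Galois extension $L/K$, the $\bbq[\Gal(L/K)]$-module $A(L)\otimes\bbq$ is free of rank $|K|$. Hence every continuous irreducible complex representation of $G_K$ occurs in $A(K^{\sep})\otimes\bbc$ with multiplicity $|K|$.
\end{thm}

Much of the work since \cite{IL1} restricts the abelian variety. Im and Larsen proved Larsen's conjecture for Jacobians of split hyperelliptic curves \cite{IL2} and for elliptic curves in characteristic zero \cite{IL4}; see also their survey \cite{IL3}. Fehm and Petersen \cite{FP1,FP2} treated all abelian varieties over ample fields, but ampleness is not known to follow from our hypotheses. Johnson \cite[\S5]{Jo} studies density on abelian varieties through symmetric powers of curves, under restrictions on the finite extensions of $K$. A related weakening of the Hilbertian property, concerning irreducible divisors on curves, appears in work of Koll\'ar \cite{Ko}.

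We take two ideas from \cite{IL1}. One is to obtain rational points by summing over a proper Galois-stable subset of a fiber. The other is to prove infinite rank by combining Hilbert irreducibility over a finitely generated subfield with a bound on torsion. The use of general finite groups $E$ acting on powers of $A$ is proposed in \cite[\S3]{IL3}, where the obstacle is to find rational curves on the quotient.

The new point is that no rational curve is needed. We take a curve $Z$, of whatever genus, on $(T\times A^E)/E$ and let $X$ be its inverse image in $T\times A^E$. Our parameter space is a complete linear system of large degree $n$ on $Z$. If a rational member $D$ has reducible inverse image in $X$, then a component of that inverse image gives a point of $A(K)$, and a dimension count shows that this point moves with $D$. So either $A(K)$ has rank $|K|$, or some $D$ is a closed point of degree $n$ which remains irreducible in $X$.

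\section{Constructing Galois Covers}

In this section $K$ is infinite and perfect, and $A/K$ is an abelian variety of dimension $g\ge1$. The degree of a closed subvariety of affine space means the sum of the degrees of the projective closures of its geometric components. Fix an affine open neighborhood $A^\circ$ of $0$ in $A$ and a closed embedding of $A^\circ$ in an affine space over $K$. Let $\delta$ be its degree.

\begin{definition}
Let $E$ be a finite group acting $K$-linearly, on the right, on an affine space. A \emph{pointed $E$-variety} is a smooth, connected, closed, $E$-stable $K$-subvariety $T$ of this space, together with a point $t_0\in T(\bar K)$ whose stabilizer in $E$ is trivial and whose orbit $t_0E$ is $G_K$-stable.
\end{definition}

We do not require $T$ to be geometrically connected. The group $G_K$ permutes the geometric components of $T$ transitively. Hence each of them meets $t_0E$, and $E$ also permutes them transitively. Put
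\begin{equation}
\label{Delta}
N=|E|,\qquad r=\dim T+gN,\qquad \Delta=(\deg T)\,\delta^N(5N)^r.
\end{equation}

\begin{prop}
\label{curve}
For every pointed $E$-variety $T$ there exist, over $K$, a smooth projective connected curve $X$ with a right action of $E$, an equivariant rational map $X\dashrightarrow T$, and a morphism $f\colon X\to A$, such that the following hold for some geometric component $X^0$ of $X$.
\begin{enumerate}
\item[(i)] The action is free on a dense open subset of $X$. The curve $Z=X/E$ is geometrically connected and has a $K$-point.
\item[(ii)] For $S\subset E$, put $f_S(x)=\sum_{e\in S}f(xe)$. If $S\neq S'$, then $f_S-f_{S'}$ is non-constant on $X^0$.
\item[(iii)] The genus of $X^0$ is at most $\Delta^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W=T\times(A^\circ)^E$, with the action
$$(t,(a_y)_{y\in E})\,e=(te,(a_{ey})_{y\in E}).$$
This is a smooth closed subvariety, of dimension $r$, of an affine space on which $E$ acts linearly. Let $w_0=(t_0,0)$, and let $W^0$ be the geometric component containing it. Let $f\colon W\to A$ be the coordinate $a_1$, so that $f(we)=a_e(w)$. For $S\neq S'$, the map
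$$f_S-f_{S'}=\sum_{e\in S}a_e-\sum_{e\in S'}a_e$$
has non-zero differential at $w_0$.

Define a homomorphism $\rho_0\colon G_K\to E$ by $\sigma w_0=w_0\rho_0(\sigma)$. The rule $\xi\mapsto\sigma(\xi)\rho_0(\sigma)^{-1}$ gives a continuous semilinear action of $G_K$ on the tangent space at $w_0$. The fixed vectors form a $K$-structure on this space, so they are Zariski-dense. Choose a fixed vector $\xi$ which is killed by none of the differentials $d(f_S-f_{S'})$, $S\neq S'$. In particular, $\xi\neq0$.

Let $R_d$ be the space of $E$-invariant functions on $W_{\bar K}$ which are restrictions of polynomials of degree $\le d$. We need two facts about these spaces.

(a) \emph{Every first-order jet at $w_0$ is the jet of an element of $R_{2N}$.} Take a product of $N-1$ squares of affine-linear functions which is non-zero at $w_0$ and vanishes at the other points of $w_0E$. Multiplying by one more affine-linear function, we can prescribe the jet at $w_0$, while the jets at the other points remain zero. Now sum the $E$-translates of the product.

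(b) \emph{The coordinate ring of $W_{\bar K}$ is integral over the subalgebra generated by $R_N$.} Indeed, the elementary symmetric functions in the $N$ translates of any coordinate function lie in $R_N$.

Set
$$M=\{h\in R_{5N}\mid h(w_0)=0,\ dh(\xi)=0\}.$$
By the choice of $\xi$, this space is $G_K$-stable and therefore defined over $K$. Let $\Omega\subset W$ be the complement of the set of its common zeros. By (a), there is $u\in R_{2N}$ with $u(w_0)=0$ and $du(\xi)=1$. Then $u^2R_N\subset M$, and in particular $u^2\in M$. By (b), the morphism from $\Omega$ to projective space defined by $M$ has finite fibers on the set $u\neq0$. The image of the irreducible variety $\Omega\cap W^0$ therefore has dimension $r$.

We use Bertini's theorem in the following form \cite[\S6]{Jou}: for a morphism from an irreducible variety over an algebraically closed field to projective space, with image of dimension $r$, the inverse image of a general linear subspace of codimension $j<r$ is irreducible of codimension $j$. Thus a general tuple $(h_1,\ldots,h_{r-1})\in M^{r-1}$ cuts out an irreducible curve in $\Omega\cap W^0$. By (a), the differentials of a general tuple are linearly independent at $w_0$. Since $K$ is infinite, we can choose a tuple over $K$ with both properties.

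Let $C$ be the closure in $W$ of the common zero set of the $h_i$ in $\Omega$, with its reduced structure. It is defined over $K$, is $E$-stable, and meets each geometric component of $W$ in an irreducible curve. Near $w_0$, the equations $h_i=0$ define a smooth curve with tangent vector $\xi$ and local parameter $u$. As $u^2\in M$, a punctured neighborhood of $w_0$ in this curve lies in $\Omega$. Hence $w_0$ is a smooth point of $C$ with tangent vector $\xi$.

Let $X$ be the smooth projective model of $C$, and let $X^0$ be the geometric component through $w_0$. The action of $E$ and the map $f$ extend to $X$, and projection gives $X\dashrightarrow T$. Both $G_K$ and $E$ are transitive on the geometric components of $X$. The orbit $w_0E$ is free, is $G_K$-stable, and meets every component, which proves (i). The choice of $\xi$ gives (ii). Finally, $C\cap W^0$ is an irreducible component of the intersection of $W$ with $r-1$ hypersurfaces of degree $\le5N$. By B\'ezout's inequality \cite[Example~12.3.1]{Fu} its degree is at most $\Delta$, so its geometric genus is at most $\Delta^2$.
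\end{proof}

\section{The Irreducibility Theorem}

\begin{lem}
\label{sums}
Over an algebraically closed field, let $\pi\colon C\to Z$ be a finite morphism of smooth projective connected curves, where $C$ has genus $\gamma\ge1$. Let $f_1,\ldots,f_n$ be morphisms from $C$ to an abelian variety $A$, with $f_1=\cdots=f_m$ for some $m\ge2\gamma$. Let $Q$ be an irreducible component of a fiber of
$$C^n\to\Pic^nZ,\qquad (x_i)\mapsto\sum_i[\pi(x_i)].$$
If $\sum_if_i(x_i)$ is constant on $Q$, then $f_i-f_1$ is constant for every $i$, and $f_1\circ\tau-f_1$ is constant for every automorphism $\tau$ of $C$ over $Z$.
\end{lem}

\begin{proof}
Let $\gamma_Z$ be the genus of $Z$, and let $B$ be the image of
$$(\pi_*,f_{1*})\colon\Pic^0C\to\Pic^0Z\times A.$$
As $\pi_*$ is surjective, $\dim B\ge\gamma_Z$. By Riemann--Roch, all fibers of $C^m\to\Pic^mC$ have dimension $m-\gamma$. The non-empty fibers of
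$$C^m\to\Pic^mZ\times A,\qquad (x_i)\mapsto\Bigl(\sum_{i\le m}[\pi(x_i)],\ \sum_{i\le m}f_1(x_i)\Bigr)$$
therefore have dimension $m-\dim B$. By hypothesis, each fiber of the projection of $Q$ to the last $n-m$ coordinates lies in one of these fibers. If $Q'\subset C^{n-m}$ is the image of this projection, then
$$n-\gamma_Z\le\dim Q\le\dim Q'+m-\dim B\le n-\gamma_Z.$$
It follows that $Q'=C^{n-m}$ and $\dim B=\gamma_Z$. The second equality implies that $f_{1*}(\ker\pi_*)$ is finite.

For two points $(x_i)$ and $(x_i')$ of $Q$, the class of $\sum_i([x_i]-[x_i'])$ belongs to $\ker\pi_*$. Thus $\sum_{i=1}^nf_1(x_i)$ takes finitely many values on $Q$ and is therefore constant there. Subtracting, we find that $\sum_{i>m}(f_i-f_1)(x_i)$ is constant on $Q'=C^{n-m}$, so each summand is constant. Similarly, $[\tau x]-[x]\in\ker\pi_*$ for all $x\in C$, so $f_1\circ\tau-f_1$ is constant.
\end{proof}

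Now let $K$ be infinite and perfect, and let $X$, $X^0$, $Z$, and $f$ be as in Proposition~\ref{curve}. Write $\pi\colon X\to Z$ for the quotient map and $\gamma$ for the genus of $X^0$. Since $X^0$ has a non-constant map to $A$, we have $\gamma\ge1$. Fix $z_0\in Z(K)$ and an integer $n\ge2^{N+1}\gamma$. The divisor $n[z_0]$ is very ample, and its complete linear system is a projective space over $K$. Let $U$ be the dense open subset consisting of the reduced divisors $D$ such that, on $\pi^{-1}(D)$, the action of $E$ is free and the map to $T$ is defined.

The sets $\pi^{-1}(D)$ are the geometric fibers of a finite \'etale cover of $U$ of degree $nN$. Passing to subsets of fibers gives a finite \'etale cover $Y\to U$ over $K$, whose geometric points are the pairs $(D,O)$ with $O\subset\pi^{-1}(D)$. The formula
$$\phi(D,O)=\sum_{x\in O}f(x)$$
defines a morphism \'etale-locally on $U$, and hence a $K$-morphism $\phi\colon Y\to A$.

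\begin{prop}
\label{moving}
Let $D\in U(K)$, and let $O$ be a non-empty proper $G_K$-stable subset of $\pi^{-1}(D)$. Then $\phi$ is non-constant on the geometric component of $Y$ containing $(D,O)$.
\end{prop}

\begin{proof}
Suppose that it is constant. Choose $x_1,\ldots,x_n\in X^0$ above the points of $D$, and let $S_i=\{e\in E\mid x_ie\in O\}$. Let $Q$ be an irreducible component, passing through $(x_i)$, of a fiber of $(X^0)^n\to\Pic^nZ$. On a neighborhood of $(x_i)$ in $Q$, the rule
$$(y_i)\mapsto\Bigl(\sum_i[\pi(y_i)],\ \bigcup_iy_iS_i\Bigr)$$
defines a morphism to $Y_{\bar K}$ which sends $(x_i)$ to $(D,O)$. Its composition with $\phi$ is $\sum_if_{S_i}(y_i)$, so this sum is constant on $Q$.

Some subset $S$ of $E$ occurs at least $n/2^N\ge2\gamma$ times among the $S_i$. Lemma~\ref{sums} and Proposition~\ref{curve}(ii) show that $S_i=S$ for all $i$. Let $\Gamma\subset E$ be the stabilizer of $X^0$. For $\tau\in\Gamma$ we have $f_S(x\tau)=f_{\tau S}(x)$, so the same two results give $\tau S=S$. Thus $S$ is a union of cosets $\Gamma e$, and
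$$O=\pi^{-1}(D)\cap\bigcup_{e\in S}X^0e.$$
Being non-empty, $O$ contains every point of $\pi^{-1}(D)$ on some geometric component of $X$. Since $G_K$ preserves $O$ and is transitive on these components, $O=\pi^{-1}(D)$. This is a contradiction.
\end{proof}

The next proposition uses two known facts about an infinite finitely generated field $K_0$. First, $K_0$ is Hilbertian \cite[Chap.~9, Th.~4.2]{Lang}. Second, for any $d$, an abelian variety over $K_0$ has only finitely many torsion points in separable extensions of $K_0$ of degree $\le d$; see \cite[\S4]{IL1} or \cite[Prop.~6]{IL2}.

\begin{prop}
\label{specialize}
Let $K$ be a field which is not locally finite, $A/K$ an abelian variety, $U$ a dense open subset of $\bbp^s_K$, and $Y'\to U$ a finite \'etale morphism. Let $\phi\colon Y'\to A$ be a $K$-morphism which is non-constant on every geometric component of $Y'$. If $Y'(K)\to U(K)$ is surjective, then $\rk A(K)=|K|$.
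\end{prop}

\begin{proof}
We may assume $U\subset\bba^s$. All the data descend to an infinite finitely generated subfield $K_0\subset K$. Note that every geometric fiber of $\phi$ has dimension less than $s$.

Suppose first that $\rk A(K)$ is finite. After enlarging $K_0$, we may assume that $A(K)/A(K_0)$ is torsion. Let $Y_j$ be the connected components of $Y'$ over $K_0$, and let $d_j$ be their degrees over $U$. Summing $\phi$ over the fibers of $Y_j\to U$ gives a morphism $U\to A$. It has a constant value $c_j\in A(K_0)$, because $A$ contains no rational curve.

The points $u\in U(K_0)$ over which every $Y_j$ has connected fiber are Zariski-dense, as $K_0$ is Hilbertian. For such a point $u$, choose $y\in Y'(K)$ above it, say $y\in Y_j(K)$. Every geometric point $y'$ of $Y_j$ above $u$ is conjugate to $y$ over $K_0$. A positive multiple of $\phi(y)$ lies in $A(K_0)$, so $\phi(y)-\phi(y')$ is torsion. Summing over $y'$, we see that $d_j\phi(y)-c_j$ is a torsion point defined over the separable extension $K_0(y)$ of degree $d_j$. Consequently $\phi(y)$ lies in a finite set which is independent of $u$. The points $u$ then lie in the image of finitely many fibers of $\phi$, which contradicts their density.

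The rank is therefore infinite, and this finishes the proof if $K$ is countable. Suppose that $K$ is uncountable and $\rk A(K)<|K|$. There is a field $F$ with $K_0\subset F\subset K$ and $|F|<|K|$ such that $A(K)/A(F)$ is torsion. Thus $A(K)\subset A(\bar F)$. As $K/F$ has infinite transcendence degree, we can choose $u\in U(K)$ with coordinates algebraically independent over $F$. A point $y\in Y'(K)$ above $u$ lies on $\phi^{-1}(\phi(y))$, which is defined over $\bar F$ and has dimension less than $s$. This is impossible.
\end{proof}

\begin{thm}
\label{Irreducibility}
Let $K$ be perfect and not locally finite, and let $A/K$ be a non-trivial abelian variety with $\rk A(K)<|K|$. Let $T$ be a pointed $E$-variety, and define $N$ and $\Delta$ by \eqref{Delta}. For every $n\ge2^{N+1}\Delta^2$ there are an extension $L/K$ of degree $n$, a continuous surjective homomorphism $\rho\colon G_L\to E$, and a point $t\in T(\bar K)$ such that
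$$\sigma t=t\rho(\sigma)\qquad\text{for all }\sigma\in G_L.$$
\end{thm}

\begin{proof}
By Proposition~\ref{curve}(iii), we have $n\ge2^{N+1}\gamma$, so we can form $U$, $Y$, and $\phi$ as above. Let $Y'$ be the union of the geometric components of $Y$ on which $\phi$ is non-constant. It is defined over $K$. If $G_K$ were intransitive on $\pi^{-1}(D)$ for every $D\in U(K)$, then $Y'(K)\to U(K)$ would be surjective by Proposition~\ref{moving}. Proposition~\ref{specialize} would then give $\rk A(K)=|K|$.

Hence $G_K$ is transitive on $\pi^{-1}(D)$ for some $D\in U(K)$. Choose $x\in\pi^{-1}(D)$, and let $L$ be the field of definition of $\pi(x)$. Then $[L:K]=n$, and $G_L$ is transitive on the free orbit $xE$. The homomorphism $\rho$ defined by $\sigma x=x\rho(\sigma)$ is therefore surjective. Take $t$ to be the image of $x$ in $T$.
\end{proof}

\section{The Infinite Rank Theorem}

We begin with two reductions. First, replacing $K$ by its perfect closure changes neither $G_K$ nor $|K|$ nor $\rk A(K)$. For the rank, let $q$ be a power of the characteristic. Multiplication by $q$ factors over $K$ through the relative Frobenius $A\to A^{(q)}$, which maps $A(K^{1/q})$ into $A^{(q)}(K)$. Thus $qA(K^{1/q})\subset A(K)$.

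Second, if all non-trivial abelian varieties over $K$ have positive rank, then all of them have dense sets of $K$-points. Indeed, an infinite group of $K$-points on a $K$-simple abelian variety is dense, and every abelian variety is the sum of its $K$-simple abelian subvarieties. It is therefore enough to prove the assertions about rank, and in doing so we may assume that $K$ is perfect.

\begin{proof}[Proof of Theorem~\ref{Main}]
Assume $\rk A(K)<|K|$. We show that $K$ is eventually Hilbertian. Let $T\to V$ be a connected finite \'etale cover of a smooth connected variety with a $K$-point $v_0$. We may replace $V$ by an affine neighborhood of $v_0$. We may also replace $T$ by its Galois closure, since a connected fiber of the closure maps onto the corresponding fiber of $T$. Let $E$ be the Galois group.

A finite-dimensional $E$-stable subspace generating the coordinate ring of $T$ gives an equivariant closed embedding of $T$ in an affine space with linear action. Any geometric point above $v_0$ makes $T$ a pointed $E$-variety. For each sufficiently large $n$, take $L$, $\rho$, and $t$ from Theorem~\ref{Irreducibility}. The image $v$ of $t$ belongs to $V(L)$, and $G_L$ is transitive on its geometric fiber $tE$. So $T_v$ is connected.
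\end{proof}

\begin{proof}[Proof of Theorem~\ref{Embedding}]
Put $G_0=\Gal(K'/K)$, and let $s\colon G_0\to E$ be a homomorphic section of $\alpha$. Let $T=\Spec K'\times_K\bba^E$. Its geometric points are pairs $(\iota,(b_x)_{x\in E})$, where $\iota\colon K'\to\bar K$ is a $K$-embedding, and we let $E$ act by
$$(\iota,(b_x))\,e=(\iota\circ\alpha(e),(b_{ex})).$$
The conjugates of a primitive element embed $\Spec K'$ in $\bba^{G_0}$. In the resulting embedding of $T$, the group $E$ acts by permuting coordinates, and
$$\dim T=N,\qquad\deg T=|G_0|\le N.$$

Choose representatives $x$ for the cosets $s(G_0)x$ in $E$. Since $K$ is infinite, we can assign to them pairwise non-conjugate primitive elements $\theta_x$ of $K'/K$. Extend the assignment to $E$ by setting $\theta_{s(y)x}=y(\theta_x)$ for $y\in G_0$. Let $t_0=(\iota_0,(\theta_x))$, where $\iota_0$ is the inclusion. The $\theta_x$ are distinct, so $t_0$ has trivial stabilizer. Moreover $\sigma t_0=t_0\,s(\sigma|_{K'})$ for $\sigma\in G_K$. Thus $T$ is a pointed $E$-variety, and
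$$2^{N+1}\Delta^2\le2^{N+1}N^2\delta^{2N}(5N)^{2(g+1)N}\le(2N)^{cN}$$
with $c=6g+10+2\log_2\delta$.

For $n\ge(2N)^{cN}$, take $L$, $\rho$, and $t$ from Theorem~\ref{Irreducibility}. Replacing $t$ by $te$ and $\rho$ by $e^{-1}\rho e$ for a suitable $e\in E$, we may assume that the first component of $t$ is $\iota_0$. The first component of the equation $\sigma t=t\rho(\sigma)$ now says that $\sigma|_{K'}=\alpha(\rho(\sigma))$.
\end{proof}

The following lemma adapts wreath product arguments familiar from the theory of Hilbertian fields; compare \cite{HJ} and \cite[\S13.8]{FJ}. Taking $n$ to be prime compensates for the passage from $K$ to $L$.

\begin{lem}
\label{normal}
Under the hypotheses of Theorem~\ref{Embedding}, let $H_1$ and $H_2$ be non-trivial closed normal subgroups of $G_K$, possibly equal. Then every finite group is involved in $H_1\cap H_2$.
\end{lem}

\begin{proof}
Every finite group embeds in a non-abelian finite simple group $S$, so it suffices to treat such an $S$. Choose a finite Galois extension $K'/K$ such that both $H_i$ have non-trivial image in $G_0=\Gal(K'/K)$. Let $B$ be a product of copies of $S$ indexed by $G_0$, and let $E=B\rtimes G_0$ be the regular wreath product. The subgroup $B$ is minimal normal in $E$ and has trivial centralizer. It is therefore contained in every non-trivial normal subgroup of $E$.

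Apply Theorem~\ref{Embedding} to $E\to G_0$ with a sufficiently large prime $n>|G_0|$. The index
$$[H_i:H_i\cap G_L]=[H_iG_L:G_L]$$
divides $n$ and is thus prime to $|G_0|$. Hence $H_i\cap G_L$ and $H_i$ have the same image in $G_0$. So $\rho(H_i\cap G_L)$ is a non-trivial normal subgroup of $E$ and contains $B$. Taking commutators, we obtain
$$\rho(H_1\cap H_2\cap G_L)\supset[B,B]=B.$$
Thus $S$ is involved in $H_1\cap H_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Rank}]
Assume $\rk A(K)<|K|$. Lemma~\ref{normal} rules out (1) and (2), and Theorem~\ref{Embedding} with $K'=K$ and $E=1$ rules out (3).

For (4), we may suppose $\kappa>0$. Given a large $n$, let $N=p^d$ be the least power of $p$ exceeding $(\log n)^\kappa$. Then $N\log(2N)=o(\log n)$, so $n\ge(2N)^{cN}$ for all sufficiently large $n$. By Theorem~\ref{Embedding}, there is an extension $L/K$ of degree $n$ such that $G_L$ maps onto $(\bbz/p\bbz)^d$. It has at least $N>(\log n)^\kappa$ continuous homomorphisms to $\bbz/p\bbz$, so (4) fails.
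\end{proof}

\begin{remark}
\label{free}
A free profinite group $G$ of finite rank $e\ge2$ has the property described in Theorem~\ref{Embedding}. To see this, suppose that $G$ and $E$ both map onto $G_0$, and let $n>\max(4,N)$. Choose a surjection from $G$ onto the alternating group of degree $n$. The kernel of $G\to G_0$ still maps onto this simple group, so the inverse image $H$ of a point stabilizer has index $n$ and maps onto $G_0$. As $H$ is free of rank $1+(e-1)n>N$, Gasch\"utz's lemma \cite[\S17.7]{FJ} lifts $H\to G_0$ to a surjection $H\to E$. Thus Larsen's conjecture does not follow from Theorem~\ref{Embedding} by group theory alone.
\end{remark}

\section{Spectra of Galois Groups}

Theorem~\ref{Spectrum} follows by restriction of scalars, in the manner of \cite[\S5]{IL1}.

\begin{proof}[Proof of Theorem~\ref{Spectrum}]
Let $G=\Gal(L/K)$, and let $R$ be the Weil restriction of $A_L$ to $K$. The group $G$ acts on $R$ by $K$-automorphisms, and $R(K)=A(L)$ as $G$-modules. Over $L$, the variety $R$ is a product of $|G|$ copies of $A$, which $G$ permutes simply transitively.

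Let $\varepsilon$ be a primitive central idempotent of $\bbq[G]$, and choose a positive integer $m$ with $m\varepsilon\in\bbz[G]$. The description of $R_L$ shows that the image $B$ of $m\varepsilon\colon R\to R$ is a non-trivial abelian variety over $K$. By Theorem~\ref{Main} or Theorem~\ref{Rank}, $\rk B(K)=|K|$. Since $m\varepsilon$ acts on $B$ as multiplication by $m$,
$$B(K)\otimes\bbq\subset\varepsilon\,(A(L)\otimes\bbq).$$
The right side has dimension at most $|L|=|K|$. Hence every irreducible $\bbq[G]$-module occurs in $A(L)\otimes\bbq$ with multiplicity exactly $|K|$. The free module of rank $|K|$ has the same multiplicities, so the two modules are isomorphic. Finally, a continuous irreducible complex representation of $G_K$ factors through some such $G$, and its isotypic component in $A(K^{\sep})\otimes\bbc$ lies in $A(L)\otimes\bbc$.
\end{proof}

\end{document}
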